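\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,fullpage}
\allowdisplaybreaks

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\nG}{\nabla_{\!G}}
\newcommand{\jun}{{\bf 1}_{\rm jun}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}{\bf Definition}

\begin{document}

\title{\sc Complete photonic band gaps for non-magnetic dielectrics on thin three-dimensional networks}
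\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of complete spectral gaps for the Maxwell operator in $\R^3$ with constant magnetic permeability and a scalar permittivity taking two values. The phase of high permittivity is a thin neighbourhood of an arbitrary connected network of bounded geometry, which may be periodic, quasicrystalline or disordered. The ratio of the endpoints of the gap can be made arbitrarily large. In the periodic case we find both endpoints asymptotically, in terms of the homogenised matrix of the network, and show that the number of bands below the gap equals the number of edges minus the number of vertices per period.
\end{abstract}

\section{Introduction}
\label{intro}

This paper shows that a three-dimensional dielectric with no magnetic response can forbid the propagation of light, in all directions and polarisations, over an interval of frequencies. Such ``complete band gaps'' were proposed in \cite{Yablonovitch}, \cite{John}. They were found numerically for the diamond structure in \cite{HCS} and for a cubic scaffold of rods in \cite{SH}. The problem of proving their existence is surveyed in \cite{Kuchment}. It has been solved for scalar operators and for two-dimensional crystals, by high-contrast asymptotics \cite{FK}, \cite{HL}, \cite{Zhikov2000} and with computer assistance \cite{HPW}. For the full system in $\R^3$ the closest result is that of Filonov \cite{Filonov}, who obtained gaps by a choice of piecewise constant permittivity and permeability. Optical materials, however, have constant permeability. High-contrast asymptotics for this case were developed in \cite{BBF}, \cite{ChCo}, \cite{LVJA}, but to our knowledge the existence of a complete gap has not been proved. It enters as a hypothesis in the theory of Anderson localisation of light \cite{FigotinKlein}. For amorphous networks there is numerical evidence of a gap \cite{EKN}, while two-dimensional computations \cite{KST} indicate that gaps seen in finite disordered samples may close in infinite volume.

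We prove that a complete gap opens for every sufficiently thin network of bounded geometry, periodic or not, once its permittivity is high enough. The method comes from the work of Cherednichenko and D'Onofrio \cite{ChDO} on scalar homogenisation. They describe a thin structure by a measure, split off the mean in each Floquet fibre, and control the rest by a Poincar\'e inequality that is uniform in the quasimomentum. Uniformity of this kind is what a \emph{complete} gap requires. We apply the idea to two measures at once, the Lebesgue measure and a measure carried by the network. The coupling between them is due to the logarithmically large inductance of a thin rod. This mechanism is known from the formal theory of metallic wire media \cite{Pendry}, \cite{SF}, and was analysed rigorously for parallel fibres in \cite{BF}. Our logarithmic cut-off functions are those of \cite{CM}.

Sections \ref{spaces} and \ref{Floquet} introduce the function spaces and the Floquet transform. The results are stated in Section \ref{main_result} and proved in Sections \ref{validity}--\ref{conclusion}. They require a very high contrast, and do not cover the moderate contrasts used in experiments.

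\begin{definition}
\label{network}
A network is a union $G\subset\R^3$ of closed segments $e\in\cE$ (edges), with the set of endpoints $\cV$ (vertices), such that for some $c_0\in(0,1)$ the following conditions hold.

{\rm (a)} Edges have length at most $1/c_0.$ Distinct vertices, as well as edges without a common endpoint, are at distance at least $c_0.$ Edges with a common endpoint form an angle of at least $c_0.$

{\rm (b)} Every ball of radius $1/c_0$ contains a vertex, and any two vertices $x,x'$ are joined in $G$ by a path of length at most $|x-x'|/c_0.$
\end{definition}

Every connected triply periodic graph with finitely many straight edges per period, meeting only at their endpoints, is a network. So is the set of edges of an icosahedral quasiperiodic tiling by rhombohedra. A disordered example is the cubic grid with a space diagonal added in an arbitrary, for instance random, set of cells.

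For small $\ep>0$ we set
\[
r:=\exp(-2\pi/\ep^2),\qquad D:=\{x:\dist(x,G)<r\},\qquad d\mu:=(\pi r^2)^{-1}{\bf 1}_D\,dx,
\]
so that $\mu$ approximates the length measure on $G.$ For $\tau>0$ consider the permittivity
\begin{equation}
\eta:=1+\frac{\tau}{\pi r^2}{\bf 1}_D,\qquad\text{\it i.e.}\quad \eta\,dx=dx+\tau\,d\mu.
\label{eta}
\end{equation}
An electric field of frequency $\omega$ satisfies $\curl\curl E=\omega^2\eta E.$ We write $(\cdot,\cdot),$ $\|\cdot\|$ for the inner product and norm in $L^2(dx),$ and $(\cdot,\cdot)_\mu,$ $\|\cdot\|_\mu$ for those in $L^2(d\mu).$ Our object of study is the self-adjoint operator
\[
\cA^\ep:=\tau\ep^{-2}\eta^{-1}\curl\curl,
\]
defined by the closed form $\ep^{-2}(\curl E,\curl Z)$ on $H(\curl):=\{E\in[L^2]^3:\curl E\in[L^2]^3\}$ and the inner product
\[
\langle E,Z\rangle:=\tau^{-1}(E,Z)+(E,Z)_\mu.
\]
Its spectral parameter is $\nu=\tau\ep^{-2}\omega^2.$ Equivalently, $\cA^\ep$ is the Maxwell operator of the medium (\ref{eta}) scaled by the factor $\ep/\sqrt\tau.$ Its kernel contains all gradients, so fields orthogonal to the kernel satisfy $\dv(\eta E)=0.$ Since $\curl$ is unbounded and its range is not closed, the positive spectrum of $\cA^\ep$ accumulates both at infinity and at zero. Hence every interval in $(0,\infty)$ that is free of spectrum lies in a \emph{gap}, with positive spectrum on either side.

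All function spaces are complex. Unless stated otherwise, positive constants $C,c$ depend only on $G$ and on the numbers $\tau_0,$ $M$ of Theorem \ref{main_theorem}. We always assume that $\tau\ge\tau_0$ and that $\ep$ is small, in particular $r^{1/2}\le\ep^2.$ By $O(\ep)$ we denote a quantity of norm at most $C\ep.$

\section{Function spaces on a network and on its neighbourhood}
\label{spaces}

We orient each edge $e,$ from $x_e^-$ to $x_e^+,$ and denote by $\ell_e$ and $t_e$ its length and unit tangent. Functions on vertices and on edges are given the Hilbert norms
\[
\|v\|_\cV^2:=\sum_{x\in\cV}|v(x)|^2,\qquad \|J\|_\cE^2:=\sum_{e\in\cE}\ell_e|J_e|^2.
\]
For $v$ on $\cV$ and a continuous vector field $F$ we set
\[
(\nG v)_e:=\ell_e^{-1}\bigl(v(x_e^+)-v(x_e^-)\bigr),\qquad (\gamma F)_e:=\ell_e^{-1}\int_eF\cdot t_e,
\]
so that $\gamma\nabla w=\nG w$ for smooth $w.$ The operator $\nG$ is bounded, and the equation $\nG^*J=0$ is Kirchhoff's law for the currents $J_e.$

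Near $e$ we write points as $x_e^-+st_e+y$ with $y\perp t_e,$ and put $m(s):=\min\{s,\ell_e-s\}.$ By Definition \ref{network}(a), the point $x_e^-+st_e$ is at distance at least $c\,m(s)$ from all other edges. We can therefore fix $K\ge1$ such that on the double cone $C_e:=\{K|y|<2m(s)\}$ one has
\begin{equation}
\dist(\cdot,e')\ge6m(s)/K\qquad\forall\,e'\ne e.
\label{cones}
\end{equation}
In particular, $e$ is the only nearest edge for the points of $C_e,$ and the cones are disjoint. The set $D$ is covered by the \emph{rods} and \emph{junctions}
\[
D_e:=\{m(s)>Kr,\ |y|<r\},\qquad D_x:=\bigcup_{e\ni x}\bigl\{p:\dist(p,e)<r,\ (p-x)\cdot t_{e,x}<(K+1)r\bigr\},
\]
where $t_{e,x}=\pm t_e$ points away from the vertex $x.$ A junction overlaps each adjacent rod in a cylinder of length $r.$ It has diameter at most $Cr$ and is a union of convex sets containing the ball $B(x,r),$ hence is star-shaped with respect to this ball. It follows that the Poincar\'e constant of $D_x$ is at most $Cr,$ and that $r^{-1}D$ is a Lipschitz domain with constants independent of $r.$ We denote by $\jun$ the indicator of the union of the junctions, and by
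\[
\theta(s):=\min\bigl\{1,(m(s)/r-K)_+\bigr\}
\]
a cut-off function on $D_e$ that vanishes at its ends and equals one outside the junctions.

The analogue of $\gamma$ for fields in $L^2(d\mu),$ and its adjoint, are
\[
(\gamma_rE)_e:=\ell_e^{-1}\int_{D_e}E\cdot t_e\,d\mu,\qquad \gamma_r^*J=\sum_{e\in\cE}J_et_e{\bf 1}_{D_e}.
\]
Both are contractions, and $\gamma_r\gamma_r^*=1+O(r).$ For $\psi\in H^1(D)$ we set $\|\psi\|_{1,\mu}:=\|\psi\|_\mu+\|\nabla\psi\|_\mu.$ We denote by $[\psi](x)$ the mean of $\psi$ over $D_x,$ and by $\psi^\circ(s)$ its mean over a cross-section of a rod. Conversely, for $v$ on $\cV$ let $\iota v$ be the continuous function on $D$ that is affine in $s$ on each rod and equals $v(x)$ on the remaining part of $D_x.$ Then
\begin{equation}
\|\nabla\iota v-\gamma_r^*\nG v\|_\mu+\|[\iota v]-v\|_\cV\le Cr\|\nG v\|_\cE.
\label{iota}
\end{equation}

\begin{lemma}
For all $\psi\in H^1(D)$ and $u\in H^1(\R^3)$ one has
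\begin{gather}
\|\gamma_r\nabla\psi-\nG[\psi]\|_\cE\le Cr^{1/2}\|\nabla\psi\|_\mu,\label{grad_avg}\\
c\|\psi\|_{1,\mu}\le\|[\psi]\|_\cV+\|\nabla\psi\|_\mu\le C\|\psi\|_{1,\mu},\label{equiv}\\
\ep\|u\|_\mu+\|\jun u\|_\mu\le C\|u\|_{H^1}.\label{trace}
\end{gather}
\end{lemma}
\begin{proof}
By the Poincar\'e and trace inequalities in $D_x,$ the value of $\psi^\circ$ at the end of an adjacent rod differs from $[\psi](x)$ by at most $Cr^{1/2}\|\nabla\psi\|_{L^2(D_x,d\mu)}.$ Since $\ell_e(\gamma_r\nabla\psi)_e$ is the increment of $\psi^\circ$ along $D_e,$ this gives (\ref{grad_avg}). It also gives (\ref{equiv}), when combined with the one-dimensional Sobolev inequality for $\psi^\circ$ and the Poincar\'e inequalities in the cross-sections and junctions.

In a plane $s={\rm const},$ the means of $u$ over the circles $|y|=r$ and $|y|=1$ differ by at most $\ep^{-1}\|\nabla u\|_{L^2(|y|<1)},$ by the Cauchy--Schwarz inequality along radii. Together with the trace and Poincar\'e inequalities in the two discs, this proves (\ref{trace}) on the rods. On the junctions we use $\|u\|_{L^2(D_x)}\le Cr\|u\|_{L^6(D_x)}\le Cr\|u\|_{H^1(B(x,1))}.$
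\end{proof}

Next we show that on a thin rod a regular field is, up to a gradient, nearly constant and tangential.

\begin{lemma}
\label{potential}
For each $U\in[H^1(\R^3)]^3$ there is $\psi_U\in H^1(D)$ such that $\|\psi_U\|_{1,\mu}\le C(\|U\|_\mu+\|\nabla U\|)$ and
\[
\|U-\gamma_r^*\gamma_rU-\nabla\psi_U\|_\mu\le C\bigl(\|\nabla U\|+\|\jun U\|_\mu+r\|U\|_\mu\bigr).
\]
\end{lemma}
\begin{proof}
Let $c_e=(1+O(r))(\gamma_rU)_e$ be the mean of $U\cdot t_e$ over $D_e.$ The function
\[
\psi_U(s,y):=\int_{Kr}^s\bigl(U^\circ(s')\cdot t_e-c_e\bigr)ds'+\theta(s)\,U^\circ(s)\cdot y
\]
vanishes at both ends of $D_e,$ and we set $\psi_U=0$ outside the rods. Denoting by $U^\circ_\perp$ the part of $U^\circ$ orthogonal to $t_e,$ we have on $D_e$
\[
U-c_et_e-\nabla\psi_U=(U-U^\circ)-\theta\,\bigl((U^\circ)'\cdot y\bigr)t_e+(1-\theta)U^\circ_\perp-\theta'\,(U^\circ\cdot y)t_e.
\]
The first two terms are bounded in $L^2(d\mu)$ by $Cr\|\nabla U\|_\mu\le C\|\nabla U\|.$ The last two are bounded by $C\|\jun U\|_\mu,$ as $|\theta'||y|\le1.$ Both estimates follow.
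\end{proof}

\section{Floquet transform}
\label{Floquet}

Suppose that $G,$ with the orientation of its edges, is invariant under a lattice with basis $l_1,l_2,l_3$ and cell $Q.$ Put $Q':=\{\varkappa:\varkappa\cdot l_j\in[-\pi,\pi),\ j=1,2,3\}$ and $e_\varkappa(x):=\exp({\rm i}\varkappa\cdot x).$ A function on $\R^3,$ $D,$ $\cV$ or $\cE$ is $\varkappa$-quasiperiodic if the shift by a lattice vector $l$ multiplies it by $e_\varkappa(l).$ The transform
\[
({\mathcal F}u)(\varkappa,\cdot):=|Q'|^{-1/2}\sum_lu(\cdot+l)\,\overline{e_\varkappa(l)}
\]
maps each of our $L^2$ spaces unitarily onto the direct integral over $Q'$ of the corresponding spaces of quasiperiodic functions, with norms taken over one period, {\it cf.} \cite[Section 3]{ChDO}. It commutes with differentiation, $\nG$ and $\gamma.$

Let $\cA^\ep_\varkappa$ be defined in the same way as $\cA^\ep,$ on $\varkappa$-quasiperiodic fields. We use the following standard facts \cite{Kuchment}. The spectrum of $\cA^\ep$ is the closure of the union of $\spec(\cA^\ep_\varkappa)$ over all $\varkappa\in Q'.$ For $\varkappa\ne0$ the kernel of $\cA^\ep_\varkappa$ consists of the gradients of quasiperiodic functions. The rest of its spectrum is a sequence of eigenvalues $0<\nu_1(\varkappa)\le\nu_2(\varkappa)\le\dots,$ the \emph{bands}, which tend to infinity and are continuous on $Q'\setminus\{0\}.$

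For a non-periodic network we put $Q':=[-\pi,\pi)^3.$ In either case, let $\Pi$ be the Fourier multiplier with symbol ${\bf 1}_{Q'},$ and let $\cB$ be its range. In a fibre, $\Pi$ extracts the mean:
\[
\Pi u=e_\varkappa|Q|^{-1}\int_Q\overline{e_\varkappa}\,u\,dx.
\]
Derivatives are bounded operators on $\cB.$ The Sobolev embedding therefore gives, for each fixed $R,$
\begin{equation}
\sum_{x\in\cV}\,\sup_{B(x,R)}|w|^2\le C_R\|w\|^2_{H^2}\le C_R'\|w\|^2,\qquad w\in\cB.
\label{sampling}
\end{equation}
In particular, for $w\in\cB$ and $F\in\cB^3$ one has
\begin{equation}
\|w\|_{1,\mu}+r^{-1/2}\|\jun w\|_\mu\le C\|w\|,\qquad \|[w]-w\|_\cV\le Cr\|\nabla w\|,\qquad\|\gamma_rF-\gamma F\|_\cE\le Cr\|F\|.
\label{band}
\end{equation}
Since $Q'$ is a neighbourhood of zero, each $E\in H(\curl)$ has the Helmholtz decomposition
\begin{equation}
E=F+V+\nabla\phi,\qquad F:=\Pi E,\quad\dv V=0,\quad\Pi V=0,\quad\Pi\phi=0,
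\label{Helmholtz}
\end{equation}
where $V$ and $\phi$ are in $H^1$ and
\begin{equation}
\|\curl F\|+\|V\|_{H^1}\le C\|\curl E\|.
\label{V_est}
\end{equation}

The constructions of Sections \ref{spaces} and \ref{estimates} commute with lattice shifts, and the estimates there are obtained by summing local ones. Like (\ref{sampling})--(\ref{V_est}), they hold both in the whole space and, for periodic $G,$ in each fibre, with sums and integrals taken over one period.

\section{Asymptotic location of the gap}
\label{main_result}

The width of the gap is governed by the constant $a$ in the following Poincar\'e-type property, which plays the role of \cite[Assumption 4.1]{ChDO}. It concerns the network alone and involves neither $\ep$ nor $\tau.$

\begin{assumption}
\label{ass}
There are $a,C_{\rm P}>0$ such that for all $F\in\cB^3$ and $v\in\ell^2(\cV)$ one can find $w\in\cB$ with
\begin{gather}
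\|v-w\|_\cV+\|\nabla w\|\le C_{\rm P}\|\nG v\|_\cE,\label{P1}\\
\sqrt a\,\|F+\nabla w\|\le\|g\|_\cE+C_{\rm P}\bigl(\|\nabla F\|+\|\nG^*g\|_\cV\bigr),\qquad g:=\gamma F+\nG v.\label{P2}
\end{gather}
\end{assumption}

In Section \ref{validity} we show that \emph{every} network has this property. For a periodic network one can take $a$ to be the least eigenvalue of the homogenised matrix of the length measure on $G,$ which is defined by the cell problem
\begin{equation}
A^{\rm hom}\xi\cdot\overline\xi:=|Q|^{-1}\min_{N\ {\rm periodic}}\|\gamma\xi+\nG N\|_\cE^2,\qquad\xi\in{\mathbb C}^3.
\label{Ahom}
\end{equation}
This real symmetric matrix is positive definite. Indeed, if the minimum vanishes, then $\xi\cdot x+N(x)$ is constant on $\cV,$ and so $\xi=0.$ Constants below may depend on $a$ and $C_{\rm P}.$

\begin{theorem}
\label{main_theorem}
Let $G$ be a network, let $a$ be as in Assumption \ref{ass}, and fix $\tau_0>0,$ $M>1.$ There are $C,\ep_0>0$ such that for all $\ep<\ep_0$ and $\tau\ge\tau_0$ one has
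\begin{equation}
\spec(\cA^\ep)\cap\bigl(1+C\ep,\ \min\{1+a\tau,M\}-C\ep\bigr)=\emptyset.
\label{main_est}
\end{equation}
\end{theorem}

\begin{theorem}
\label{edges}
Fix $\tau>0,$ and for small $\ep$ let $(\nu_-,\nu_+)$ be the gap of $\cA^\ep$ containing the interval in (\ref{main_est}). With $C$ depending on $G$ and $\tau,$ the following statements hold.

{\rm (i)} For every network, $|\nu_--1|\le C\ep.$

{\rm (ii)} If $G$ is periodic and $a$ is the least eigenvalue of $A^{\rm hom},$ then $|\nu_+-(1+a\tau)|\le C\ep.$

{\rm (iii)} If $G$ is periodic and $n_G$ is the number of edges minus the number of vertices per period, then
\[
\nu_{n_G}(\varkappa)\le\nu_-<\nu_+\le\nu_{n_G+1}(\varkappa)\qquad\forall\,\varkappa\in Q'\setminus\{0\}.
\]
\end{theorem}

The unit cubic grid has $a=1$ and $n_G=3-1,$ and the diamond network has $n_G=4-2.$ In both cases the gap separates the second band from the third, as in the computations of \cite{SH}, \cite{HCS}.

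\begin{corollary}
\label{cor_main}
{\rm (i)} For every network and every $M>1$ there are $r_0,C>0$ with the following property. If $r<r_0$ and the permittivity equals one outside $D$ and any constant larger than $Cr^{-2}$ in $D,$ then the Maxwell operator has a gap $(\omega_-^2,\omega_+^2)$ with $\omega_+^2\ge M\omega_-^2.$

{\rm (ii)} For all $0<\alpha<\beta$ there are periodic, isotropic, non-magnetic two-phase media with a gap whose endpoints are arbitrarily close to $\alpha$ and $\beta.$
\end{corollary}
\begin{proof}[Proof of Corollary \ref{cor_main}]
For (i), apply Theorem \ref{main_theorem} with $\tau_0=M/a$ and with $M+1$ in place of $M.$ For (ii), apply Theorem \ref{edges} to the cubic grid with $\tau=\beta/\alpha-1,$ and note that $\alpha\cA^\ep$ is the Maxwell operator of a scaled copy of the medium.
\end{proof}

With more than two phases one can prescribe any number of gaps.

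\begin{theorem}
\label{many}
Let $1=\beta_0<\beta_1<\dots<\beta_{n+1}.$ There is a family of periodic, isotropic, non-magnetic media with $n+2$ phases, indexed by $\ep,$ whose spectra have the following properties. Each $\beta_k$ lies within $C\ep$ of the spectrum, with $C$ independent of $\ep.$ Each compact subset of $\bigcup_{k=0}^n(\beta_k,\beta_{k+1})$ is free of spectrum for small $\ep.$
\end{theorem}

A formal argument explains the two endpoints. A rod of unit length has capacitance $\tau$ and inductance $\ep^{-2},$ so all closed loops of the network resonate at $\nu=1.$ A slowly varying field then sees the effective permittivity $1+\tau(1-\nu)^{-1}A^{\rm hom},$ which is negative definite exactly when $1<\nu<1+a\tau.$ The proof has to show that no other field, of any wavelength, has its frequency in this range.

\section{Validity of (\ref{P1})--(\ref{P2}) for all networks}
\label{validity}

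\subsection{Poincar\'e inequality for a periodic network}

\begin{proposition}
For a periodic network, Assumption \ref{ass} holds with $a$ equal to the least eigenvalue of $A^{\rm hom}.$
\end{proposition}
\begin{proof}
By the unitarity of $\mathcal F$ and the triangle inequality in $L^2(Q'),$ it suffices to prove (\ref{P1})--(\ref{P2}) in each fibre, uniformly in $\varkappa.$ There $F=e_\varkappa f$ with $f\in{\mathbb C}^3,$ and $v=e_\varkappa(v_0+v_1),$ where $v_0$ is a constant and $v_1$ is periodic with zero mean over the vertices. We set $w:=e_\varkappa v_0.$

Joining $x$ to $x+l_j$ by a path gives $|e_\varkappa(l_j)-1||v(x)|\le C\|\nG v\|_\cE$ for $j=1,2,3.$ Hence $|\varkappa|\|v\|_\cV\le C\|\nG v\|_\cE.$ Moreover, $\|\nG v_1\|_\cE\le\|\nG v\|_\cE+C|\varkappa|\|v\|_\cV.$ The Poincar\'e inequality on the finite connected quotient graph now yields
\begin{equation}
\|v_1\|_\cV+|\varkappa|\|v\|_\cV\le C\|\nG v\|_\cE,
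\label{uniformP}
\end{equation}
which implies (\ref{P1}).

Put $\xi:=f+{\rm i}v_0\varkappa,$ so that $F+\nabla w=e_\varkappa\xi$ and $g=\gamma(e_\varkappa\xi)+\nG(e_\varkappa v_1).$ On each edge, $e_\varkappa$ differs from a constant of modulus one by at most $C|\varkappa|.$ By (\ref{Ahom}) and (\ref{uniformP}),
\begin{align*}
\|g\|_\cE&\ge\|\gamma\xi+\nG v_1\|_\cE-C|\varkappa|\bigl(|\xi|+\|v_1\|_\cV\bigr)\\
&\ge\sqrt a\,\|F+\nabla w\|-C|\varkappa|\bigl(|f|+\|\nG v\|_\cE\bigr).
\end{align*}
Finally, multiplying the identity $\|\nG v\|_\cE^2=(v,\nG^*g)_\cV-(\nG v,\gamma F)_\cE$ by $|\varkappa|$ and using (\ref{uniformP}), we obtain
\[
|\varkappa|\|\nG v\|_\cE\le C\bigl(\|\nG^*g\|_\cV+|\varkappa||f|\bigr).
\]
Since $|\varkappa||f|\le C\|\nabla F\|,$ the bound (\ref{P2}) follows.
\end{proof}

\subsection{Connectivity argument for a general network}

\begin{proposition}
Every network satisfies Assumption \ref{ass} with some $a>0.$
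\end{proposition}
\begin{proof}
Let $\chi_j=\chi(\cdot-j),$ $j\in{\mathbb Z}^3,$ be a smooth partition of unity with compact supports $S_j.$ For each $j$ choose four vertices, within distance $1/c_0$ of $j$ and of its three shifts by $20/c_0$ along the coordinate axes. They span a uniformly non-degenerate simplex. Let $L_j$ be the affine function equal to $v$ at these vertices, and set $w_0:=\sum_j\chi_jL_j.$ The linear map $v\mapsto w_0$ reproduces affine functions.

By Definition \ref{network}(b), the vertices that lie in $S_j$ or influence $w_0$ on $S_j$ are joined by paths of bounded length inside a ball $B_j\supset S_j$ of fixed radius centred at $j.$ Subtracting a constant from $v,$ we obtain
\begin{equation}
\max_{\cV\cap S_j}|v-w_0|+\sup_{S_j}\bigl(|\nabla w_0|+|\nabla^2w_0|\bigr)\le C\max_{e\subset B_j}|(\nG v)_e|.
\label{local}
\end{equation}
The same bound applied to $v(x)+F(j)\cdot x$ gives
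\[
\sup_{S_j}|F+\nabla w_0|\le C\max_{e\subset B_j}|g_e|+C\sup_{B_j}|\nabla F|.
\]
We square, sum over $j$ and use (\ref{sampling}) to get $\|F+\nabla w_0\|\le C(\|g\|_\cE+\|\nabla F\|).$

Now let $w:=\Pi w_0.$ As $F+\nabla w=\Pi(F+\nabla w_0),$ the bound (\ref{P2}) holds with some $a>0.$ The bound (\ref{P1}) follows from (\ref{local}) and from $\|w_0-w\|_\cV\le C\|w_0-w\|_{H^2}\le C\|\nabla^2w_0\|.$
\end{proof}

\section{Estimates for low-frequency fields}
\label{estimates}

The first lemma expresses the smallness of the capacity of $D$ in the surrounding space.

\begin{lemma}
\label{extension}
Each $\psi\in H^1(D)$ has an extension $\widetilde\psi\in H^1(\R^3)$ with $\|\nabla\widetilde\psi\|\le C\ep\|\psi\|_{1,\mu}.$
\end{lemma}
\begin{proof}
The function $\zeta(\rho):=\min\{1,\log_+(1/\rho)/\log(1/r)\}$ equals one for $\rho\le r$ and satisfies
\begin{equation}
\int_{\R^2}\bigl(\zeta(|y|)^2+\zeta'(|y|)^2\bigr)dy\le C\ep^2.
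\label{zeta}
\end{equation}
We split $\psi$ into three parts and extend them separately.

Let $\chi_x,$ $x\in\cV,$ be translates of a fixed smooth function, with disjoint supports and equal to one near $x.$ The first part is $\sum_x[\psi](x)\chi_x.$ We extend it from $D$ by multiplying it by $\zeta(\dist(\cdot,G)).$ This factor has $H^1$ norm at most $C\ep$ on every unit ball, so the required bound follows from (\ref{equiv}).

The difference $\psi_1:=\psi-\sum_x[\psi](x)\chi_x$ satisfies $\|\psi_1\|_{1,\mu}\le C\|\psi\|_{1,\mu}$ and $[\psi_1]=0.$ Hence
\begin{equation}
\|\jun\psi_1\|_\mu\le Cr\|\psi\|_{1,\mu}.
\label{psi1}
\end{equation}
On $D_e$ put $f_e(s):=\theta(s)\psi_1^\circ(s),$ and continue $f_e$ by zero to $(0,\ell_e).$ By (\ref{psi1}) one has $\sum_e\|f_e\|^2_{H^1(0,\ell_e)}\le C\|\psi\|_{1,\mu}^2.$ The second part is $\sum_ef_e{\bf 1}_{D_e}.$ Take a Lipschitz function $\vartheta$ equal to one on $[0,1]$ and to zero on $[2,\infty).$ The function
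\[
f_e(s)\,\vartheta\bigl(K|y|/m(s)\bigr)\,\zeta(|y|)
\]
vanishes outside $C_e$ and coincides with $f_e{\bf 1}_{D_e}$ on $D.$ The gradient of its middle factor is at most $C/m(s).$ By (\ref{zeta}) and Hardy's inequality $\|f_e/m\|_{L^2}\le C\|f_e'\|_{L^2},$ its Dirichlet integral is at most $C\ep^2\|f_e\|^2_{H^1},$ as required.

The third part is $\psi_2:=\psi_1-\sum_ef_e{\bf 1}_{D_e}.$ By (\ref{psi1}) and the Poincar\'e inequality in the cross-sections, $r^{-1}\|\psi_2\|_\mu+\|\nabla\psi_2\|_\mu\le C\|\psi\|_{1,\mu}.$ Extension by local reflections from the uniformly Lipschitz domain $r^{-1}D$ gives
\[
\|\nabla\widetilde\psi_2\|\le C\bigl(r^{-1}\|\psi_2\|_{L^2(D)}+\|\nabla\psi_2\|_{L^2(D)}\bigr)\le Cr\|\psi\|_{1,\mu}.\qedhere
\]
\end{proof}

The second lemma says that the inductance matrix of the network is diagonal to leading order.

\begin{lemma}
\label{inductance}
There is a linear map $J\mapsto Z_J\in[H^1]^3$ such that
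\begin{gather}
(\nabla U,\nabla Z_J)+(U,Z_J)=\ep^2(\gamma_rU,J)_\cE\qquad\forall\,U\in[H^1]^3,\label{Z_eq}\\
\|Z_J\|+\|Z_J-\gamma_r^*J\|_\mu\le C\ep^2\|J\|_\cE,\qquad\|\curl Z_J\|\le\ep(1+C\ep^2)\|J\|_\cE.\label{Z_est}
\end{gather}
\end{lemma}
\begin{proof}
The solution to (\ref{Z_eq}) is
\[
Z_J=\ep^2\sum_{e\in\cE}J_et_ek_e,\qquad k_e(p):=\int_{D_e}\frac{\exp(-|p-q|)}{4\pi|p-q|}\,d\mu(q).
\]
The mean of $|p-q|^{-1}$ over a disc of radius $r$ with centre $q_0$ equals $R^{-1}+O(rR^{-2}),$ where $R:=r+|p-q_0|.$ Integrating along $e,$ we obtain, with $\rho:=\dist(p,e),$
\[
0\le k_e(p)\le C\exp(-\rho)\Bigl(1+\log_+\frac1{r+\rho}\Bigr),\qquad p\in\R^3,
\]
and
\[
k_e=\frac1{4\pi}\log\frac{s(\ell_e-s)}{r^2}+O(1)=\ep^{-2}+O\bigl(1+|\log m(s)|\bigr)\qquad\text{on }D_e.
\]
In view of (\ref{cones}), on every rod $D_{e'},$ in its own coordinates, we thus have
\[
\bigl|k_e-\ep^{-2}{\bf 1}_{D_e}\bigr|\le C\exp\bigl(-\dist(e,e')\bigr)\bigl(1+|\log m(s)|\bigr).
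\]
On a junction, whose $\mu$-measure is at most $Cr,$ we have $k_e\le C\ep^{-2}\exp(-\rho).$ Therefore, on every unit cube $B,$ both $\|k_e\|_{L^2(B,dx)}$ and $\|k_e-\ep^{-2}{\bf 1}_{D_e}\|_{L^2(B,d\mu)}$ are at most $C\exp(-\dist(B,e)).$ A unit cube meets a bounded number of edges, so the Schur test gives the first estimate in (\ref{Z_est}). The second follows by taking $U=Z_J$ in (\ref{Z_eq}):
\[
\|\curl Z_J\|^2\le\|\nabla Z_J\|^2\le\ep^2(Z_J,\gamma_r^*J)_\mu\le\ep^2(1+C\ep^2)\|J\|^2_\cE.\qedhere
\]
\end{proof}

With a field $E\in H(\curl),$ decomposed as in (\ref{Helmholtz}), we associate
\[
I:=\gamma_rE,\qquad v:=[\phi],\qquad g:=\gamma F+\nG v,\qquad \tn{E}:=\|E\|+\|E\|_\mu+\ep^{-1}\|\curl E\|.
\]
The next statement reduces the Maxwell problem to relations between these quantities. By homogeneity it also applies when $\tn{E}\le C.$

\begin{proposition}
\label{structure}
Suppose that $\tn{E}\le1.$ Then $\|\nG v\|_\cE\le C$ and
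\begin{gather}
\bigl|\ep^{-2}(\curl E,\curl Z_J)-(I-g,J)_\cE\bigr|\le C\ep\|J\|_\cE\qquad\forall\,J,\label{S1}\\
\|I-g\|_\cE\le\ep^{-1}\|\curl E\|+C\ep.\label{S2}
\end{gather}
If in addition $\dv(\eta E)=0,$ then
\begin{gather}
\|\nabla F\|+\|\nG^*I\|_\cV\le C\ep,\label{S3}\\
\|E\|_\mu^2=\|I\|_\cE^2+O(\ep),\label{S4}\\
\|E\|\le\|F+\nabla w\|+C\ep\bigl(1+\|v-w\|_\cV+\|\nabla w\|\bigr)\qquad\forall\,w\in\cB.\label{S5}
\end{gather}
\end{proposition}
\begin{proof}
By (\ref{V_est}) we have $\|\curl F\|+\|V\|_{H^1}\le C\ep.$ Then (\ref{trace}) and (\ref{band}) give
\begin{equation}
\|F\|_\mu+\|V\|_\mu+\|\nabla\phi\|_\mu\le C,\qquad\|\jun(F+V)\|_\mu\le C\ep.
\label{parts}
\end{equation}
From (\ref{grad_avg}) and (\ref{band}) we infer that $\|\nG v\|_\cE\le C$ and
\begin{equation}
I=\gamma_r(F+V)+\nG v+O(r^{1/2})=g+\gamma_rV+O(r^{1/2}).
\label{I_split}
\end{equation}
Since $\dv V=0,$ the identity (\ref{Z_eq}) yields
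\[
(\curl E,\curl Z_J)=(\curl\curl F,Z_J)+(\nabla V,\nabla Z_J)=\ep^2(\gamma_rV,J)_\cE+(\curl\curl F-V,Z_J).
\]
The last term is at most $C\ep^3\|J\|_\cE,$ because $\|\curl\curl F\|\le C\|\curl F\|.$ Together with (\ref{I_split}) this proves (\ref{S1}). Taking $J=I-g$ and using (\ref{Z_est}) gives (\ref{S2}).

Now let $\dv(\eta E)=0,$ that is, $(E,\nabla\psi)+\tau(E,\nabla\psi)_\mu=0$ for all $\psi\in H^1(\R^3).$ The second term depends only on the restriction of $\psi$ to $D.$ Testing with the extension of Lemma \ref{extension}, we obtain
\begin{align}
\tau|(E,\nabla\psi)_\mu|&\le C\ep\|E\|\|\psi\|_{1,\mu}\qquad\forall\,\psi\in H^1(D),\label{Q1}\\
\intertext{and consequently}
|(E,\nabla\psi)|&\le C\ep\|E\|\|\psi\|_{1,\mu}\qquad\forall\,\psi\in H^1(\R^3).\label{Q2}
\end{align}

For $\psi=\dv F\in\cB$ one has $(E,\nabla\psi)=-\|\dv F\|^2.$ Hence (\ref{Q2}) and (\ref{band}) give $\|\dv F\|\le C\ep,$ and so $\|\nabla F\|^2=\|\dv F\|^2+\|\curl F\|^2\le C\ep^2.$ Taking $\psi=\iota u$ in (\ref{Q1}) and using (\ref{iota}), we get $|(I,\nG u)_\cE|\le C\ep\|u\|_\cV$ for all $u.$ This proves (\ref{S3}).

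Next, put $U:=F+V$ and $\psi:=\psi_U+\phi-\iota v,$ with $\psi_U$ from Lemma \ref{potential}. We know that $\|\nabla U\|\le C\ep.$ By (\ref{iota}), (\ref{equiv}) and (\ref{parts}) one has $\|\psi\|_{1,\mu}\le C.$ Using also (\ref{I_split}), we obtain
\begin{equation}
E-\nabla\psi=U-\nabla\psi_U+\nabla\iota v=\gamma_r^*I+O(\ep)\qquad\text{in }L^2(d\mu).
\label{E_on_D}
\end{equation}
Taking the inner product with $E$ in $L^2(d\mu)$ and applying (\ref{Q1}) gives (\ref{S4}).

Finally, for $w\in\cB$ we write
\[
\|E\|^2=(E,F+\nabla w)+(E,V)+\bigl(E,\nabla(\phi-w)\bigr).
\]
By (\ref{equiv}), (\ref{band}) and (\ref{parts}) one has $\|\phi-w\|_{1,\mu}\le C(1+\|v-w\|_\cV+\|\nabla w\|).$ Thus (\ref{S5}) follows from (\ref{Q2}) and $\|V\|\le C\ep.$
\end{proof}

\section{Conclusion of the proofs}
\label{conclusion}

\subsection{Absence of spectrum}
\label{absence}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
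Let $\nu=1+\sigma\in[1,M]$ belong to $\spec(\cA^\ep).$ In the spectral subspace of a sufficiently short interval around $\nu,$ choose $E$ with $\|E\|^2+\|E\|_\mu^2=1.$ Then $\dv(\eta E)=0$ and
\begin{equation}
\bigl|\ep^{-2}(\curl E,\curl Z)-\nu\langle E,Z\rangle\bigr|\le\ep\bigl(\|Z\|+\|Z\|_\mu\bigr)\qquad\forall\,Z\in H(\curl).
\label{approx}
\end{equation}
The choice $Z=E$ shows that $\tn{E}\le C,$ so Proposition \ref{structure} applies. By (\ref{Z_est}),
\begin{equation}
\bigl|\langle E,Z_J\rangle-(I,J)_\cE\bigr|\le C\ep^2\tn{E}\,\|J\|_\cE.
\label{mass}
\end{equation}
Taking $Z=Z_J$ in (\ref{approx}) and using (\ref{S1}), we therefore obtain
\begin{equation}
I-g=\nu I+O(\ep),\qquad\text{\it i.e.}\quad g=-\sigma I+O(\ep).
\label{circuit}
\end{equation}

We derive two opposite inequalities between $\|E\|$ and $\|I\|_\cE.$ First, we combine (\ref{circuit}), (\ref{S2}), the bound (\ref{approx}) with $Z=E,$ and (\ref{S4}):
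\[
\nu^2\|I\|_\cE^2\le\ep^{-2}\|\curl E\|^2+C\ep\le\nu\bigl(\tau^{-1}\|E\|^2+\|I\|_\cE^2\bigr)+C\ep.
\]
Hence
\begin{equation}
\sigma\|I\|_\cE^2\le\tau^{-1}\|E\|^2+C\ep.
\label{first}
\end{equation}
Second, (\ref{S3}) and (\ref{circuit}) give $\|\nabla F\|+\|\nG^*g\|_\cV\le C\ep.$ Using in (\ref{S5}) the function $w$ of Assumption \ref{ass}, we find that $\sqrt a\,\|E\|\le\|g\|_\cE+C\ep.$ Hence
\begin{equation}
a\|E\|^2\le\sigma^2\|I\|_\cE^2+C\ep.
\label{second}
\end{equation}

By (\ref{S4}) we have $\|E\|^2+\|I\|_\cE^2\ge1-C\ep,$ so (\ref{second}) implies $\|I\|_\cE\ge c.$ Substituting (\ref{second}) into (\ref{first}) now yields
\[
\sigma\Bigl(1-\frac{\sigma}{a\tau}\Bigr)\le C\ep.
\]
If $\sigma\le a\tau/2,$ it follows that $\sigma\le2C\ep.$ Otherwise $a\tau-\sigma\le2C\ep.$ This proves (\ref{main_est}).
\end{proof}

\subsection{Endpoints of the gap and the number of bands}

\begin{proof}[Proof of Theorem \ref{edges}]
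Here constants may depend on $\tau,$ so $\tn{\cdot}$ is equivalent to the form norm of $\cA^\ep+1,$ uniformly in $\ep.$ Suppose that $\nu$ is fixed and that $E^0\in H(\curl)$ satisfies $\|E^0\|_\mu\ge c$ and
\begin{equation}
\bigl|\ep^{-2}(\curl E,\curl E^0)-\nu\langle E,E^0\rangle\bigr|\le C\ep\qquad\text{whenever }\tn{E}\le1.
\label{quasi}
\end{equation}
Then $(\cA^\ep+1)^{-1/2}(\cA^\ep-\nu)E^0=O(\ep),$ and by the spectral theorem $\nu$ lies within $C\ep$ of the spectrum. The same is true in a fibre. In view of Theorem \ref{main_theorem}, for (i) and (ii) it suffices to construct such fields for $\nu=1$ and $\nu=1+a\tau.$

(i) By Definition \ref{network}(b), there is a closed path in $G$ that follows a large circle and winds once around its axis. Let $J_e$ be the signed number of times that it traverses $e.$ Then $J\ne0$ because of the winding, and $\nG^*J=0.$ Thus $(g,J)_\cE$ is the circulation of $F$ along the path. By Stokes' theorem and (\ref{sampling}), it is at most $C\|\curl F\|\le C\ep$ in modulus. Now (\ref{S1}) and (\ref{mass}) show that $E^0=Z_J$ satisfies (\ref{quasi}) with $\nu=1.$

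(ii) We work in the fibre $\varkappa=0,$ where $F$ is the mean of $E.$ Let $\xi$ be a real unit vector with $A^{\rm hom}\xi=a\xi,$ let $N$ be a minimiser in (\ref{Ahom}), and put $J:=\gamma\xi+\nG N.$ Then $\nG^*J=0$ and
\[
(g,J)_\cE=(\gamma F,J)_\cE=|Q|\,F\cdot A^{\rm hom}\xi=a(E,\xi).
\]
Let $\widetilde\psi$ be the periodic extension of $\iota N-\psi_\xi$ given by Lemma \ref{extension}, where $\psi_\xi$ comes from Lemma \ref{potential}. The field $Y:=\xi+\nabla\widetilde\psi$ satisfies
\[
\curl Y=0,\qquad\|Y-\xi\|+\|Y-\gamma_r^*J\|_\mu\le C\ep.
\]
Put $\nu:=1+a\tau$ and $E^0:=\nu Z_J-a\tau Y.$ Then $E^0=-a\tau\xi+O(\ep)$ in $L^2(dx)$ and $E^0=\gamma_r^*J+O(\ep)$ in $L^2(d\mu).$ For $\tn{E}\le1$ we therefore have, using (\ref{S1}) in the second line,
\begin{align*}
\langle E,E^0\rangle&=(I,J)_\cE-a(E,\xi)+O(\ep),\\
\ep^{-2}(\curl E,\curl E^0)&=\nu\bigl((I,J)_\cE-a(E,\xi)\bigr)+O(\ep).
\end{align*}
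This is (\ref{quasi}).

(iii) Put $\nu_*:=1+a\tau/2,$ which lies in the gap. The bands are continuous on the connected set $Q'\setminus\{0\},$ so the number of them below $\nu_*$ does not depend on $\varkappa.$ We compute it for one fixed $\varkappa\ne0.$ By (\ref{uniformP}), the operator $\nG$ is injective in this fibre. Hence $\ker\nG^*$ has dimension $n_G.$

For $J\in\ker\nG^*$ let $E=Z_J+\nabla\psi$ be the projection of $Z_J$ onto the $\langle\cdot,\cdot\rangle$-orthogonal complement of the gradients. Then $\|\nabla\psi\|_\mu\le C\|J\|_\cE.$ By (\ref{grad_avg}) and (\ref{Z_est}) one has $(\gamma_rE,J)_\cE=(1+O(\ep^2))\|J\|_\cE^2,$ so that
\[
\|E\|_\mu\ge(1-C\ep^2)\|J\|_\cE,\qquad\ep^{-1}\|\curl E\|\le(1+C\ep^2)\|J\|_\cE.
\]
The min-max principle gives $\nu_{n_G}(\varkappa)\le1+C\ep^2<\nu_*.$

Conversely, let $E$ be a combination of eigenfunctions with eigenvalues in $(0,\nu_*),$ normalised by $\|E\|^2+\|E\|_\mu^2=1.$ Proposition \ref{structure} applies to $E.$ Since $\|\nabla F\|=|\varkappa|\|F\|,$ the bound (\ref{S3}) gives $\|F\|\le C\ep,$ while (\ref{uniformP}) gives $\|v\|_\cV\le C.$ Then (\ref{S5}) with $w=0$ shows that $\|E\|\le C\ep,$ and (\ref{S4}) shows that $\|I\|_\cE\ge1-C\ep.$ As $\nG^*$ is a fixed matrix and $\nG^*I=O(\ep),$ the projection of $I$ onto $\ker\nG^*$ is non-zero. The span of these eigenfunctions is thus mapped injectively into $\ker\nG^*,$ and its dimension is at most $n_G.$
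\end{proof}

\subsection{Media with several gaps}

\begin{proof}[Proof of Theorem \ref{many}]
Attach to each vertex of the unit cubic grid, periodically, $n$ small triangles that meet the grid and each other only at that vertex. For the resulting network $G$ the matrix $A^{\rm hom}$ is still the identity, because $N$ in (\ref{Ahom}) can be chosen so that $\gamma\xi+\nG N$ vanishes on the triangles. Set $\tau:=\beta_{n+1}-1.$ Let $b:=1/\beta_k$ on the rods of the $k$th triangle at each vertex, and $b:=1$ elsewhere in $D.$ We replace (\ref{eta}) by $\eta\,dx=dx+\tau b\,d\mu,$ so that now
\[
\langle E,Z\rangle=\tau^{-1}(E,Z)+(bE,Z)_\mu,
\]
and consider the corresponding operator $\cA^\ep.$

The estimates (\ref{S1}), (\ref{S2}) do not involve $\eta.$ In the rest of the proof of Proposition \ref{structure}, the only change is that $(bE,\nabla\psi)_\mu$ appears in (\ref{Q1}). Hence (\ref{Q2}), (\ref{E_on_D}), (\ref{S5}) and the bound for $\nabla F$ are unchanged. Since $b$ is constant on each rod, the remaining statements of (\ref{S3}), (\ref{S4}) become
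\[
\nG^*(bI)=O(\ep),\qquad(bE,E)_\mu=(bI,I)_\cE+O(\ep).
\]
Likewise, (\ref{mass}) holds with $bI$ in place of $I.$

Let $\nu$ be a point of the spectrum in a fixed compact subset of $\bigcup_k(\beta_k,\beta_{k+1}),$ and allow constants to depend on this set. Choose $E$ as in (\ref{approx}), now normalised by $\|E\|^2+(bE,E)_\mu=1.$ In place of (\ref{circuit}) we obtain $g=(1-\nu b)I+O(\ep).$ Orient the triangles cyclically. Kirchhoff's law at their two free vertices shows that $I$ is constant on each of them, up to an error of total norm $O(\ep).$ The sum of $\ell_eg_e$ over a triangle is the circulation of $F,$ and by (\ref{sampling}) these circulations have $\ell^2$ norm $O(\ep).$ As $|1-\nu/\beta_k|\ge c,$ the restriction of $I$ to the triangles is $O(\ep).$ Thus $bI=I+O(\ep),$ and the argument of Section \ref{absence} applies from (\ref{circuit}) onwards. It places $\nu$ within $C\ep$ of $\beta_0$ or $\beta_{n+1},$ which is impossible for small $\ep.$

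It remains to find spectrum near each $\beta_k.$ For $1\le k\le n,$ let $J$ be the unit current around one copy of the $k$th triangle. Then $bJ=J/\beta_k,$ and as in part (i) of the preceding proof $E^0=Z_J$ satisfies (\ref{quasi}) with $\nu=\beta_k.$ For $\beta_0$ we use a square of the grid, and for $\beta_{n+1}$ the field constructed in part (ii). In both cases $J$ vanishes on the triangles, so the calculations are unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBF}
Bouchitt\'e, G., Bourel, C., and Felbacq, D., 2017. Homogenization near resonances and artificial magnetism in three dimensional dielectric metamaterials. {\it Arch. Ration. Mech. Anal.} {\bf 225}, 1233--1277.

\bibitem{BF}
Bouchitt\'e, G., and Felbacq, D., 2006. Homogenization of a wire photonic crystal: the case of small volume fraction. {\it SIAM J. Appl. Math.} {\bf 66}, 2061--2084.

\bibitem{ChCo}
Cherednichenko, K., and Cooper, S., 2018. Asymptotic behaviour of the spectra of systems of Maxwell equations in periodic composite media with high contrast. {\it Mathematika} {\bf 64}, 583--605.

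\bibitem{ChDO}
Cherednichenko, K., and D'Onofrio, S., 2018. Operator-norm convergence estimates for elliptic homogenisation problems on periodic singular structures. {\it arXiv preprint}.

\bibitem{CM}
Cioranescu, D., and Murat, F., 1997. A strange term coming from nowhere. In {\it Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, 45--93.

\bibitem{EKN}
Edagawa, K., Kanoko, S., and Notomi, M., 2008. Photonic amorphous diamond structure with a 3D photonic band gap. {\it Phys. Rev. Lett.} {\bf 100}, 013901.

\bibitem{FigotinKlein}
Figotin, A., and Klein, A., 1997. Localization of classical waves II: electromagnetic waves. {\it Comm. Math. Phys.} {\bf 184}, 411--441.

\bibitem{FK}
Figotin, A., and Kuchment, P., 1996. Band-gap structure of spectra of periodic dielectric and acoustic media. I, II. {\it SIAM J. Appl. Math.} {\bf 56}, 68--88, 1561--1620.

\bibitem{Filonov}
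Filonov, N., 2003. Gaps in the spectrum of the Maxwell operator with periodic coefficients. {\it Comm. Math. Phys.} {\bf 240}, 161--170.

\bibitem{HL}
Hempel, R., and Lienau, K., 2000. Spectral properties of periodic media in the large coupling limit. {\it Comm. Partial Differential Equations} {\bf 25}, 1445--1470.

\bibitem{HCS}
Ho, K. M., Chan, C. T., and Soukoulis, C. M., 1990. Existence of a photonic gap in periodic dielectric structures. {\it Phys. Rev. Lett.} {\bf 65}, 3152--3155.

\bibitem{HPW}
Hoang, V., Plum, M., and Wieners, C., 2009. A computer-assisted proof for photonic band gaps. {\it Z. Angew. Math. Phys.} {\bf 60}, 1035--1052.

\bibitem{John}
John, S., 1987. Strong localization of photons in certain disordered dielectric superlattices. {\it Phys. Rev. Lett.} {\bf 58}, 2486--2489.

\bibitem{KST}
Klatt, M. A., Steinhardt, P. J., and Torquato, S., 2022. Wave propagation and band tails of two-dimensional disordered systems in the thermodynamic limit. {\it Proc. Natl. Acad. Sci. USA} {\bf 119}, e2213633119.

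\bibitem{Kuchment}
Kuchment, P., 2001. The mathematics of photonic crystals. In {\it Mathematical Modeling in Optical Science}, SIAM, 207--272.

\bibitem{LVJA}
Lipton, R., Viator, R., Jim\'enez Bola\~nos, S., and Adili, A., 2022. Bloch waves in high contrast electromagnetic crystals. {\it ESAIM Math. Model. Numer. Anal.} {\bf 56}, 1483--1519.

\bibitem{Pendry}
Pendry, J. B., Holden, A. J., Stewart, W. J., and Youngs, I., 1996. Extremely low frequency plasmons in metallic mesostructures. {\it Phys. Rev. Lett.} {\bf 76}, 4773--4776.

\bibitem{SF}
Silveirinha, M. G., and Fernandes, C. A., 2005. Homogenization of 3-D-connected and nonconnected wire metamaterials. {\it IEEE Trans. Microw. Theory Tech.} {\bf 53}, 1418--1430.

\bibitem{SH}
S\"oz\"uer, H. S., and Haus, J. W., 1993. Photonic bands: simple-cubic lattice. {\it J. Opt. Soc. Amer. B} {\bf 10}, 296--302.

\bibitem{Yablonovitch}
Yablonovitch, E., 1987. Inhibited spontaneous emission in solid-state physics and electronics. {\it Phys. Rev. Lett.} {\bf 58}, 2059--2062.

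\bibitem{Zhikov2000}
Zhikov, V. V., 2000. On an extension of the method of two-scale convergence and its applications. {\it Sb. Math.} {\bf 191}, 973--1014.

\end{thebibliography}
\end{document}
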